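# Truly Subquartic Algorithms for Vertex Connectivity Problems

Claude

*Autonomous unpublished manuscript*

## Abstract

Huang, Long, Saranurak and Wang showed that, under 4-clique conjectures, combinatorial algorithms need $n^{4-o(1)}$ time for all-pairs and Steiner vertex connectivity, and $n^{3-o(1)}$ time for single-source vertex connectivity. They asked whether these bounds extend to general algorithms. We show that they do not. With high probability,

1. all-pairs and Steiner vertex connectivity can be computed in $n^{(6+3\omega(1,2,1))/4+o(1)}=O(n^{3.938})$ time, and
2. single-source vertex connectivity can be computed in $n^{(5+3\omega)/4+o(1)}$ time, which is $O(n^{2.938})$ by the recent bound $\omega\le 9/4$.

Both bounds hold for exact maximum flow values in directed graphs with polynomially bounded integer capacities. This also answers Trabelsi's question of whether All-Pairs Max-Flow has a truly subquartic algorithm.

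## 1 Introduction

The vertex connectivity $\kappa(u,v)$ is the largest number of internally disjoint paths between $u$ and $v$. One maximum flow computes it in $\hat O(n^2)$ time [CKL+22]. Repeating this solves the single-source problem (SSVC) in $\hat O(n^3)$ time and the all-pairs problem (APVC) in $\hat O(n^4)$ time. Throughout, $\tilde O$ hides polylogarithmic factors, and $\hat O,\hat\Omega$ hide $n^{o(1)}$ factors.

Building on [AGI+19], Huang, Long, Saranurak and Wang [HLSW23] proved that these naive algorithms are conditionally optimal among combinatorial algorithms, even in undirected unweighted graphs. For general algorithms their APVC lower bound is only $\hat\Omega(n^{\omega(1,2,1)})$, where $\omega(a,b,c)$ is the rectangular matrix multiplication exponent. They left the following question open.

> *Do the quartic and cubic barriers survive fast matrix multiplication?*

Later work simplified the lower bound [FJMY25] and gave an $\hat O(m^2)$-time algorithm for undirected APVC [Tra25], which is still quartic on dense graphs. The closest results concern verification. Trabelsi gave subquartic *nondeterministic* algorithms for All-Pairs Max-Flow, first with vertex or unit edge capacities [Tra25] and then with polynomially bounded edge capacities [Tra26]. The latter paper, from November 2026, lists an $O(n^{4-\epsilon})$-time algorithm as an open problem.

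### 1.1 Our Results

**All-pairs and Steiner vertex connectivity.** We answer the question by giving faster algorithms.

**Theorem 1.1.** *APVC and Steiner vertex connectivity can be solved with high probability in $\hat O(n^{(6+3\omega(1,2,1))/4})$ time.*

This is $O(n^{3.938})$ by the bound $\omega(1,2,1)\le 3.250035$ of [ADV+25]. The recent rectangular bounds in [Uzn26, ABZ26] lower the exponent further.

**Single-source vertex connectivity.** The same method applies to a smaller set of pairs.

**Theorem 1.2.** *SSVC can be solved with high probability in $\hat O(n^{(5+3\omega)/4})$ time.*

This is subcubic whenever $\omega<7/3$. The preprint [Ope26] proves $\omega\le 9/4$, which gives $\hat O(n^{47/16})$.

**Directed graphs with capacities.** Both theorems are special cases of the following one.

**Theorem 1.3.** *In a directed graph with polynomially bounded integer edge capacities, the exact maximum flow values can be computed with high probability for all pairs in $\hat O(n^{(6+3\omega(1,2,1))/4})$ time, and for any $n$ given pairs in $\hat O(n^{(5+3\omega)/4})$ time.*

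| Dense graphs | Conditional combinatorial lower bound | Previous algorithm | This paper |
|---|---|---|---|
| APVC, Steiner | $\hat\Omega(n^4)$ | $\hat O(n^4)$ | $O(n^{3.938})$ |
| Directed All-Pairs Max-Flow | $\hat\Omega(n^4)$ | $\hat O(n^4)$ | $O(n^{3.938})$ |
| SSVC | $\hat\Omega(n^3)$ | $\hat O(n^3)$ | $O(n^{2.938})$, using [Ope26] |

**Discussion and open problems.** Our algorithms are not combinatorial, so they are consistent with [HLSW23]. They do not match the lower bound $\hat\Omega(n^{\omega(1,2,1)})$, and the exact exponent of APVC remains open.

### 1.2 Technical Overview

We design a single-pair algorithm that takes subquadratic time apart from a few products of adjacency matrices with vectors. When it runs for many pairs in lockstep, these products combine into matrix multiplications. Trabelsi used such batching to check certificates [Tra25, Tra26]. Our task is to find the answers.

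We follow a central path for the minimum cut linear program. Our *soft-degree barrier* has total weight $\tilde O(n)$, like the Lee–Sidford barrier [LS14], but it can be evaluated with matrix-vector products. We traverse the path in $\tilde O(\sqrt{n/B})$ rounds, each starting within $\tilde O(B)$ of its optimal value.

Within a round, an edge is *soft* if the barrier already penalizes its movement in proportion to its capacity. Soft edges are handled by regularized gradient steps on a sparsifier, in the spirit of Sherman [She13].

The remaining *hard* edges cannot be sparsified in this way. We cover almost all of them by shallow random trees and require each tree to move nearly rigidly. We then cut the tree edges that carry large Lagrange multipliers. Only $\tilde O(B)$ cuts are needed, and each costs $\tilde O(1)$ products. Other known ingredients are credited where they are used.

### 1.3 Organization

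Section 2 collects notation and tools. Section 3 derives the main theorems from a minimization lemma. Section 4 reduces that lemma to a single random step, and Section 5 implements the step.

## 2 Preliminaries

We write $z_+=\max(z,0)$, $\operatorname{clip}(z)=\max(-1,\min(1,z))$, and
$$H(z)=\min(z^2,|z|),\qquad h(z)=|z|+e^{-|z|},\qquad k(z)=e^{-z}-1+z .$$
Note that $h''(z)=e^{-|z|}$. We assume that $n$ is sufficiently large.

**Vertex connectivity and flows.** Let $\lambda(s,t)$ be the maximum flow value. Replace each vertex $v$ by a unit arc $v_{\rm in}\to v_{\rm out}$, and each edge $uv$ by unit arcs $u_{\rm out}\to v_{\rm in}$ and $v_{\rm out}\to u_{\rm in}$. Then $\kappa(u,v)=\lambda(u_{\rm out},v_{\rm in})$. Steiner vertex connectivity is the minimum of $\kappa$ over pairs of given terminals. So it suffices to prove Theorem 1.3.

**Layers and products.** Split each capacity into its binary digits, and separate the arcs $(u,v)$ with $u<v$ from those with $u>v$. This gives $O(\log n)$ *layers*. Each has a uniform capacity and is a simple graph when directions are ignored. An *edge* $e$ is an arc of a layer, and $c_e$ is its capacity. We write $N(u)$ for the undirected neighborhood of $u$ in the layer under discussion.

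A *product* multiplies the adjacency matrix of a layer, or its transpose, by a vector. Fix a parameter $1\le B\le\sqrt n$. A computation is **cheap** if it uses $\tilde O(B)$ products and $\hat O(n^2/B)$ additional time.

**Scales and precision.** The *scales* are the powers of two between $S_0=n^{-\Theta(1)}$ and $8n^2$. Let $\Lambda=\Theta(\log n)$ be a power of two. We first choose $S_0$ small enough, and then $\Lambda/\log n$ large enough. In particular, there are at most $\Lambda$ scales and $1+\ln(1+8n^2/S_0)\le\Lambda$.

A quantity is *negligible* if these choices make it smaller than any prescribed inverse polynomial. **We omit negligible additive terms from inequalities.** We also condition on the success of subroutines that succeed with high probability. This increases expectations of nonnegative variables by a factor of at most $1+o(1)$.

We describe arithmetic over the reals. Fixed-point numbers with $O(\log n)$ bits suffice, with the precision chosen last. Indeed, all points lie in a polynomially bounded box, so rounding coefficients changes objectives and sampling distributions negligibly. The solver below returns points on the grid of its thresholds.

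**Known tools.** A *hinge* is a function $w(\delta_u-\delta_v-\theta)_+$ with $w\ge0$.

**Theorem 2.1** ([CKL+22, BNW22]). *Consider minimizing a linear function plus a sum of hinges over $\delta\in\mathbb R^V$, subject to $\delta_t=0$ and constraints $\delta_u-\delta_v\le\theta$. Suppose there are $m$ hinges and constraints, the data have $O(\log n)$ bits, and an optimum exists. Then an optimum and its Lagrange multipliers can be found with high probability in $\hat O(m+n)$ time.*

This problem is the dual of minimum-cost flow. An optimal flow gives the multipliers, and shortest paths in its residual graph give $\delta$.

**Theorem 2.2** ([SS11]). *For a connected $m$-edge graph with polynomially bounded weight ratio, the following hold with high probability.*

1. *In $\tilde O(m)$ time one can find vectors $p_u\in\mathbb R^{O(\log n)}$ such that $\|p_u-p_v\|^2$ approximates the effective resistance between $u$ and $v$ within a constant factor.*
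2. *Sample $O(n\log n)$ edges independently, proportionally to constant-factor estimates of weight times resistance, and reweight them. The resulting Laplacian is within a factor 2 of the original.*

**Range sums.** The next lemma extends the bucketing of Matoušek [Mat91], which [Tra26] applies to vertex potentials.

**Lemma 2.3.** *Fix a layer, a scale $S$, and vectors $y,x,w\in\mathbb R^V$. After cheap preprocessing, for any vertex $u$ and intervals $I,I'$, the sum*
$$\sum_{v\in N(u):\ y_v\in I,\ x_v\in I'}w_v\,e^{-|y_u-y_v|/S}$$
*can be computed in $\tilde O(n/B)$ time. The same holds without the exponential factor.*

*Proof.* Build a two-dimensional range tree on the points $(y_v,x_v)$, stopping at sets of size $n/B$. It has $\tilde O(B)$ canonical sets. Each range is a disjoint union of $O(\log^2n)$ canonical sets and $\tilde O(n/B)$ further vertices, which we scan directly.

Split $I$ at $y_u$. For a canonical set below $y_u$ with largest $y$-value $y_0$, the exponential factors as $e^{-(y_u-y_0)/S}e^{-(y_0-y_v)/S}$. One product therefore prepares its contribution for every $u$. Sets above $y_u$ are symmetric. ∎

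Thus $\tilde O(n)$ range sums are cheap. Binary search on the *second key* $x$, with ties broken by index, lets us list or sample neighbors in a range at $\tilde O(1)$ range sums per edge. The sampling weights may be any nonnegative weights formed from $\tilde O(1)$ terms of the above type, with coefficients depending on $u$.

## 3 The Upper Bounds

This section proves the following single-pair theorem and deduces Theorem 1.3 from it.

**Theorem 3.1.** *Given the layers and $1\le B\le\sqrt n$, the value $\lambda(s,t)$ can be computed with high probability using $\tilde O(\sqrt{nB})$ products and $\hat O(n^{5/2}/B^{3/2})$ additional time.*

### 3.1 The Soft-Degree Barrier

For $0<\tau\le2n^2$, let
$$Y_\tau=\{y\in[0,\tau]^V:y_s=\tau,\ y_t=0\},\qquad F(y)=\sum_{e=(u,v)}2c_e(y_u-y_v)_+ .$$
Integrating over threshold cuts shows that $\min_{Y_\tau}F=2\tau\lambda(s,t)$.

A *group* $\gamma$ consists of a layer with capacity $c$, a vertex $u$, and a scale $S$. It has a variable $a_\gamma\ge0$. Define
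$$Z_\gamma(y)=\frac{cS}{4\Lambda}\sum_{v\in N(u)}e^{-|y_u-y_v|/S},\qquad m_\gamma=e^{-a_\gamma}Z_\gamma(y),$$
$$\Phi(y,a)=F(y)+\sum_\gamma\left(m_\gamma+\tfrac12a_\gamma^2\right).$$

The function $\Phi-\frac12\|a\|^2$ is jointly convex. To see this, write $2z_+=z+|z|$ and $x_e=|y_u-y_v|$. The expression $\sum_ec_ex_e+\sum_\gamma m_\gamma$ is convex in $(x,a)$. It is also nondecreasing in each $x_e$, because $e$ occurs in at most $2\Lambda$ groups. Substituting the convex functions $x_e(y)$ therefore preserves convexity.

For fixed $y$, the optimal $a=a(y)$ satisfies $a_\gamma=m_\gamma\in[0,\Lambda]$. Put $\Phi(y)=\Phi(y,a(y))$ and $\mathrm{OPT}(\tau)=\min_{y\in Y_\tau}\Phi(y)$. Then $\mathrm{OPT}$ is convex. Since there are $\tilde O(n)$ groups,
$$F(y)\le\Phi(y)\le F(y)+\tilde O(n).\tag{1}$$
Computing $F(y)$, $\Phi(y,a)$ and $a(y)$ is cheap by Lemma 2.3.

**Lemma 3.2.** *If $y\in Y_\tau$, $\Phi(y)\le\mathrm{OPT}(\tau)+1$ and $0<\eta\le1/\Lambda$, then*
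$$\Phi((1+\eta)y)\le\mathrm{OPT}((1+\eta)\tau)+2+\tilde O(n\eta^2).$$

*Proof.* Keep $a=a(y)$ fixed. The function $F$ is homogeneous. For $0\le z\le\Lambda$,
$$e^{-(1+\eta)z}+e^{-(1-\eta)z}-2e^{-z}\le2\eta^2\Lambda^2e^{-z}.$$
Summands of $Z_\gamma$ with $|y_u-y_v|/S>\Lambda$ are negligible at all three points. Since $\sum_\gamma m_\gamma=\tilde O(n)$, we obtain
$$\Phi((1+\eta)y)+\Phi((1-\eta)y)\le2\Phi(y)+\tilde O(n\eta^2).$$
Now use $\Phi((1-\eta)y)\ge\mathrm{OPT}((1-\eta)\tau)\ge2\,\mathrm{OPT}(\tau)-\mathrm{OPT}((1+\eta)\tau)$. ∎

### 3.2 Recentering

Below, $B'\ge1$ denotes a known bound with $B'=\tilde O(B)$. The next lemma is proved in Sections 4 and 5.

**Lemma 3.3.** *Given $y\in Y_\tau$ and $a$ with entries in $[0,\Lambda]$ such that $\Phi(y,a)\le\mathrm{OPT}(\tau)+B'$, a cheap procedure minimizes $\Phi(\cdot,a)$ over $Y_\tau$ up to negligible error, with high probability.*

**Lemma 3.4.** *Given $y\in Y_\tau$ with $\Phi(y)\le\mathrm{OPT}(\tau)+B'$, a cheap procedure finds $y'\in Y_\tau$ with $\Phi(y')\le\mathrm{OPT}(\tau)+1$, with high probability.*

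*Proof.* Alternate between setting $a=a(y)$ and applying Lemma 3.3. We show that, after an application of that lemma, updating $a$ multiplies the gap to $\mathrm{OPT}(\tau)$ by at most $1-1/(16\Lambda)$. Then $O(\Lambda^2)$ alternations suffice.

Let $y$ be the output of Lemma 3.3, and let $\hat y$ be an exact minimizer of $\Phi(\cdot,a)$. Let $w$ and $\hat w$ range over corresponding exponential summands of $\Phi(y,a)$ and $\Phi(\hat y,a)$. Monotonicity in the $x_e$ gives
$$\sum(\sqrt w-\sqrt{\hat w})^2\le\Phi(y,a)+\Phi(\hat y,a)-2\Phi\big(\tfrac{y+\hat y}2,a\big).$$
The right side is negligible. By Cauchy–Schwarz, so is $\sum_\gamma|m_\gamma-\hat m_\gamma|$.

Let $(y^*,a^*)$ be a joint minimizer. Put $\Delta=a^*-a$ and $d_\gamma=m_\gamma-a_\gamma$. The directional derivative of $\Phi$ at $(\hat y,a)$ toward $(y^*,a^*)$ is at least $\sum_\gamma(a_\gamma-\hat m_\gamma)\Delta_\gamma$. Convexity of $\Phi-\frac12\|a\|^2$ then yields
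$$\Phi(y,a)-\mathrm{OPT}(\tau)\le\sum_\gamma\left(d_\gamma\Delta_\gamma-\tfrac12\Delta_\gamma^2\right)\le\sum_{\gamma\in X}d_\gamma\Delta_\gamma,$$
where $X=\{\gamma:d_\gamma\Delta_\gamma\ge\Delta_\gamma^2/2\}$.

For each $\gamma\in X$, add $\theta\Delta_\gamma$ to $a_\gamma$, where $\theta=1/(8\Lambda)$. This decreases $\Phi$ by at least
$$\theta d_\gamma\Delta_\gamma-\theta^2\Delta_\gamma^2\left(\tfrac12+m_\gamma\right)\ge(\theta-4\Lambda\theta^2)\,d_\gamma\Delta_\gamma=\frac{d_\gamma\Delta_\gamma}{16\Lambda}.$$
Here we used $m_\gamma\le\Lambda+|d_\gamma|$ and $|\Delta_\gamma|\le\Lambda$. Setting $a=a(y)$ is at least as good. ∎

### 3.3 The Final Algorithm

*Proof of Theorem 3.1.* We may assume that there is an edge. Start with $\tau=1/\sum_ec_e$ and any $y\in Y_\tau$. For every $a$, the function $\Phi(\cdot,a)$ varies by at most 3 on $Y_\tau$, so $\Phi(y)\le\mathrm{OPT}(\tau)+3$.

Apply Lemma 3.4. Then repeatedly multiply $y$ and $\tau$ by $1+\eta$, where $\eta=\sqrt{B/n}/\Lambda$, and apply Lemma 3.4 again. Lemma 3.2 supplies its hypothesis.

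After $\tilde O(\sqrt{n/B})$ cheap rounds we have $\tau\in[n^2,2n^2]$. By (1), $F(y)/(2\tau)$ is then within $\tilde O(1/n)$ of the integer $\lambda(s,t)$. ∎

*Proof of Theorem 1.3.* Suppose there are $n^j$ pairs, where $j\in\{1,2\}$. Put $\omega_j=\omega(1,1,j)=\omega(1,j,1)$. Run Theorem 3.1 for all these pairs in lockstep. One product for every run costs $\hat O(n^{\omega_j})$ in total, using $O(1)$ matrix multiplications per layer. The running time is
$$\hat O\big(\sqrt{nB}\,n^{\omega_j}+n^{j+5/2}B^{-3/2}\big).$$
Choose $B=n^{(j+2-\omega_j)/2}$, which lies in $[1,\sqrt n]$. Both terms then have exponent $(j+4+3\omega_j)/4$. A union bound over the pairs finishes the proof. ∎

## 4 Minimization with Fixed Weights

This section proves Lemma 3.3, apart from the implementation of one step. Fix $a$ and $\tau$.

For an edge $e$ and a scale $S$, let $\gamma,\gamma'$ be the groups of its endpoints in its layer, and put
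$$\beta_{e,S}=\frac{c_e}{4\Lambda}\left(e^{-a_\gamma}+e^{-a_{\gamma'}}\right).$$
These numbers sum over $S$ to at most $c_e/2$. Increase $\beta_{e,S_0}$ so that they sum to $c_e$. The smooth convex function
$$\Psi(y)=\sum_{e=(u,v)}\Big(c_e(y_u-y_v)+\sum_S\beta_{e,S}\,S\,h\big((y_u-y_v)/S\big)\Big)$$
differs from $\Phi(y,a)$ by at most $S_0\sum_ec_e$, which is negligible. Fix a minimizer $y^*$ of $\Psi$ on $Y_\tau$.

### 4.1 The Local Model

For the current point $y$, put
$$E=\Psi(y)-\Psi(y^*),\qquad g=\nabla\Psi(y),\qquad\mathcal D=Y_\tau-y,\qquad\delta^*=y^*-y .$$
From now on, orient each edge $e=uv$ so that $y_u\ge y_v$, regardless of its original direction. For any vector $\Delta$, write $\Delta_e=\Delta_u-\Delta_v$. Define
$$r_{e,S}=e^{-y_e/S},\qquad W_{e,S}=\beta_{e,S}\,S\,r_{e,S},\qquad b_e=\sum_S\beta_{e,S}(1-r_{e,S}),$$
$$Q(\Delta)=\sum_{e,S}W_{e,S}\,H(\Delta_e/S).$$

A *move* consists of $\delta\in\mathcal D$ and numbers $\chi_e\in[0,1]$ such that
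$$\chi_e>0\ \Rightarrow\ \delta_e\le-\frac{y_e}{16\Lambda},\qquad\qquad\chi_e<1\ \Rightarrow\ \delta_e\ge-\frac{y_e}{\Lambda}.\tag{2}$$
Its *force* $f$ and *progress* $P$ are defined by
$$f\cdot\Delta=\sum_{e,S}\beta_{e,S}\,r_{e,S}\operatorname{clip}(\delta_e/S)\,\Delta_e-2\sum_e\chi_eb_e\Delta_e,$$
$$P=\sum_{e,S}W_{e,S}\min\big(1,(\delta_e/S)^2\big)+\frac1\Lambda\sum_e\chi_eb_ey_e .$$
The vector $g+f$ is a proxy for the gradient at $y+\delta$. It treats an edge that has started to shrink as though its endpoints had already crossed.

**Lemma 4.1.** *Suppose $\Phi(y,a)\le\mathrm{OPT}(\tau)+B'$, and let $\varepsilon=\Lambda^{-6}$. A cheap procedure returns a random move such that, for every fixed $\delta^\circ\in\mathcal D$,*
$$\mathbb E\big[(g+f)\cdot(\delta-\delta^\circ)\big]\le\mathbb E[P]/32+\varepsilon\big(Q(\delta^\circ)+E\big).$$

We prove this lemma in Section 5.

### 4.2 The Potential Function

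The quantity $Q(\delta^*)$ may be much larger than $E$, so we need a second measure of distance to $y^*$. Let
$$\rho(z)=\begin{cases}e^{-z}&z\ge0,\\1+\ln(1+|z|)&z<0.\end{cases}$$
This function is decreasing, and it is at most $\Lambda$ on all arguments that occur.

For a term $(e,S)$, put $z=y_e/S$ and $z^*=y^*_e/S$, and let $\varsigma\in\{\pm1\}$ be the sign of $z^*$. Call the term *far* if $|z^*|\ge16(1+|z|)$. Define
$$M=\sum_{(e,S)\text{ far}}\beta_{e,S}\,S\,\rho(\varsigma z)\,|z^*| .$$
This definition does not depend on the orientations. For a move, let $E',M'$ be the values at $y+\delta$, and put
$$\Gamma=-E-(g+f)\cdot\delta^*+20\Lambda P,\qquad\alpha=\frac1{80\Lambda^2}.$$

**Lemma 4.2.** *Every move satisfies:*

1. $(g+f)\cdot\delta\ge E'-E+P/16$;
2. $Q(\delta^*)\le2M+O(\Lambda)E$;
3. $\Gamma\ge0$ *and* $M'\le(1-\alpha)M+8\Lambda\Gamma+256\Lambda^2P$.

*Proof.* We argue for one term $(e,S)$ and then sum with weights $\beta_{e,S}S$. The linear part of $\Psi$ cancels throughout. Write $d=\delta_e/S$, $z'=z+d$, $r=e^{-z}$ and $\chi=\chi_e$. The term's proxy derivative and progress are
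$$\varphi=(1-r)(1-2\chi)+r\operatorname{clip}(d),\qquad p=r\min(1,d^2)+\chi(1-r)z/\Lambda .$$

**Part 1.** We need $\varphi d-h(z')+h(z)\ge p/16$.

If $\chi<1$, then $z'\ge0$, and the left side equals
$$r\big(H(d)-k(d)\big)-2\chi(1-r)d .$$
By (2), the second summand is at least $\chi(1-r)z/(8\Lambda)$. For $d\ge-1$ we have $H(d)-k(d)\ge\min(1,d^2)/4$. For $d<-1$, (2) gives $z>\Lambda$, and $rk(d)\le e^{-z+z/\Lambda}$ is negligible.

If $\chi=1$, then $d\le-z/(16\Lambda)$, and the left side is $\int_0^{|d|}(h'(z-w)-\varphi)\,dw$. For $w\le z$ we have $h'(z-w)\ge0$. For $w>z$ we have
$$h'(z-w)\ge-\min(1,w)\ge-(1-r)-r\min(1,w).$$
The integral is therefore at least $(1-r)\min(z,|d|)+r\min(1,d^2)/2\ge p/16$.

**Part 2.** A far term satisfies $rH(z^*-z)\le2\rho(\varsigma z)|z^*|$.

Any other term has $|z^*-z|\le17(1+z)$. It is negligible if $z>\Lambda$. Otherwise, $h''\ge r/e$ on $[z-1,z+1]$ gives
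$$rH(z^*-z)\le34\Lambda\,r\min\big(1,(z^*-z)^2\big)\le O(\Lambda)\big(h(z)-h(z^*)-h'(z^*)(z-z^*)\big).$$
The weighted sum of the last bracket over all terms is at most $E$, because $\nabla\Psi(y^*)\cdot(y-y^*)\ge0$.

**Part 3.** The term's contribution to $\Gamma$ is $\Gamma_1=\Gamma_0+20\Lambda p$, where
$$\Gamma_0=h(z^*)-h(z)-\varphi(z^*-z).$$
Put $\mathrm{res}=1-\varsigma\varphi\ge0$. We first show that
$$\Gamma_1\ge0,\qquad\text{and}\qquad\mathrm{res}\cdot|z^*|\le2\Gamma_1\ \text{ if the term is far at }z'.\tag{3}$$
From $h(z^*)\ge|z^*|$ and $1-\varphi\le2r+2\chi(1-r)$ we get
$$\Gamma_0\ge\mathrm{res}\cdot|z^*|-2r(1+z)-2\Lambda p.\tag{4}$$
If $|d|\ge1/2$, then $r(1+z)\le8\Lambda p$, since $r(1+z)$ is negligible for $z>\Lambda$. In this case (4) gives both claims in (3).

Suppose $|d|<1/2$, so that $\mathrm{res}\ge r/2$. A term that is far at $z'$ has $|z^*|\ge8(1+z)$, and (4) gives the second claim.

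For the first claim, let $w\in\{z,-z\}$. Since $h''(w+x)\ge re^{-|x|}$,
$$h(z^*)-h(w)-\big(h'(w)+rd\big)(z^*-w)\ge r\min_{x\ge0}\big(k(x)-|d|x\big)\ge-rd^2 .$$
For $\chi=0$, taking $w=z$ gives $\Gamma_0\ge-rd^2$. For $\chi=1$, taking $w=-z$ and using $rz\le1-r$ gives
$$\Gamma_0\ge-rd^2+2\varphi z\ge-2rd^2-3(1-r)z .$$
As $\Gamma_0$ is affine in $\chi$, we conclude that $\Gamma_0\ge-3\Lambda p$. This proves (3).

Next we show that one of two alternatives always holds:

- **(A)** $\rho(\varsigma z')\le4\Lambda\cdot\mathrm{res}$;
- **(B)** $\rho(\varsigma z')\le(1-\alpha)\rho(\varsigma z)$ and $\rho(\varsigma z)(1+z)\le16\Lambda^2p$.

First let $\varsigma=1$, so that $\mathrm{res}=r(1-\operatorname{clip}d)+2\chi(1-r)$.

- If $d\ge1/2$, then $\rho(z')=re^{-d}$ and $r(1+z)\le8\Lambda p$, so (B) holds.
- If $d<1/2$ and $\chi=1$, then $\mathrm{res}\ge1/2$, so (A) holds.
- If $d<1/2$ and $\chi<1$, then $\mathrm{res}\ge r/2$, while $\rho(z')\le e^{-z+z/\Lambda}$ is negligible or at most $3r$. So (A) holds.

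Now let $\varsigma=-1$, so that $\mathrm{res}=r(1+\operatorname{clip}d)+2(1-\chi)(1-r)$. Alternative (A) holds unless $\mathrm{res}<1/4$. In that case, either $r\ge1/2$ and $d<-1/2$, or $z>\ln2$ and $\chi>3/4$. Each possibility implies
$$-d\ge\frac{1+z}{40\Lambda},\qquad1+z\le16\Lambda p .$$
On the interval $[-z,\,-z+(1+z)/(40\Lambda)]$ we have $|\rho'|\ge1/(2(1+z))$. Hence $\rho$ drops by at least $1/(80\Lambda)\ge\alpha\rho(-z)$, and (B) holds.

Finally, consider a term that is far at $z'$. Under (A), its contribution to $M'$ is at most $8\Lambda\Gamma_1$ by (3). Under (B), if it was far at $z$, its contribution shrinks by a factor $1-\alpha$. If it was not, its contribution is at most $16\rho(\varsigma z)(1+z)\le256\Lambda^2p$. Summing proves Part 3. ∎

*Proof of Lemma 3.3.* Repeat the update $y\leftarrow y+\delta$ for $160\Lambda^3$ steps, using Lemma 4.1 with $21B'$ in place of $B'$. Its hypothesis holds as long as $E\le20B'$.

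Taking $\delta^\circ=0$ and using Lemma 4.2(1) gives $\mathbb E[E']\le(1+\varepsilon)E$. Initially $E\le B'$, and $(1+\varepsilon)^{160\Lambda^3}\le2$. Markov's inequality for the stopped process shows that $E$ ever exceeds $20B'$ with probability at most $1/10$.

Taking $\delta^\circ=\theta\delta^*$ with $\theta=1/(1280\Lambda)$ gives
$$\mathbb E\big[E'+\theta\Gamma+P/64\big]\le(1-\theta)E+\varepsilon\big(Q(\delta^*)+E\big).$$
Let $\Pi=M+2^{14}\Lambda^2E$. Multiply the last inequality by $2^{14}\Lambda^2$ and apply Lemma 4.2(2) and (3). We obtain
$$\mathbb E[\Pi']\le\big(1-\alpha+O(\Lambda^2\varepsilon)\big)\Pi\le(1-\alpha/2)\Pi .$$
Initially $\Pi$ is polynomially bounded. Counting stopped runs as zero, its final expectation is negligible. Hence the final $E$ is negligible with probability at least $4/5$.

Perform $O(\log n)$ independent runs, aborting any run in which a subroutine fails or exceeds its budget. Return the point with the smallest value of $\Phi(\cdot,a)$. ∎

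## 5 Computing One Move

This section proves Lemma 4.1. Sections 5.1 and 5.2 handle the hard edges, Section 5.3 builds a regularizer for the soft edges, and Section 5.4 combines them.

Let $S(e)$ be the largest scale $S$ for which the *cells* $\lfloor y_u/S\rfloor$ and $\lfloor y_v/S\rfloor$ of the endpoints differ by at least 2. If there is none, let $S(e)=S_0$. Then $y_e<4S(e)$, and $y_e>S(e)$ unless $S(e)=S_0$. Whether $S(e)=S$ depends only on the two cells at scale $S$.

An edge is **hard** if $S(e)>S_0$ and both of its groups at scale $S(e)$ have $a_\gamma\ge1$. All other edges are **soft**. On soft edges we always set $\chi_e=\mathbf 1[\delta_e<-y_e/\Lambda]$, which satisfies (2). Write
$$f=f^{\rm soft}+f^{\rm hard},\qquad f^{\rm hard}\cdot\Delta=-2\sum_{e\text{ hard}}\chi_eb_e\Delta_e .$$
Computing $g$, and computing $f^{\rm soft}$ from $\delta$, are both cheap. Each coordinate takes $\tilde O(1)$ range sums, with second key $\delta$ or $\delta+y/\Lambda$.

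**Claim 5.1.** *For every move and every $\Delta$, we have $|f^{\rm soft}\cdot\Delta|\le P/64+O(\Lambda^2)Q(\Delta)$.*

*Proof.* For the clipped terms, use $\min(1,|d|)\,|x|\le\min(1,d^2)/64+64H(x)$.

Now let $e$ be soft and $S=S(e)$. Then $\beta_{e,S}=\Omega(c_e/\Lambda)$ and $r_{e,S}\ge e^{-4}$, so $b_eS\le c_eS=O(\Lambda)W_{e,S}$. Using $|x|\le1/(128\Lambda)+128\Lambda H(x)$, we get
$$2\chi_eb_e|\Delta_e|\le\frac{\chi_eb_eS}{64\Lambda}+O(\Lambda^2)\,W_{e,S}H(\Delta_e/S).$$
In the first term, either $S<y_e$, or $S=S_0$ and the term is negligible. ∎

### 5.1 The Random Tree Cover

The next lemma is a short-path analogue of the random $k$-out theorem of Holm et al. [HKTZZ19]. Its proof uses the greedy spanner [ADD+93], the sampling argument of [KKT95], and exponential shifts [MPX13].

**Lemma 5.2.** *Fix a layer and a scale $S>S_0$. A cheap procedure builds $O(\log n)$ rooted forests on $V$, whose edges we call links, and assigns each vertex a home tree containing it. Call a hard edge $uv$ of this layer and scale, with $y_u>y_v$, covered if $v$ lies in the home tree of $u$. With high probability:*

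1. *all trees have depth at most $D=4\Lambda^2$, and every link $\ell$ has $|y_\ell|\le\Lambda S$;*
2. *only $\tilde O(n)$ of these hard edges are uncovered, and the procedure lists them;*
3. *only $\tilde O(B)$ links are marked weak.*

*Moreover, for every fixed $\Delta$,*
$$\mathbb E\sum_{\ell\text{ not weak}}H(\Delta_\ell/S)\le O(\log n)\,Q(\Delta).\tag{5}$$

*Proof.* For each endpoint $u$ of one of these hard edges, define
$$n_u=\sum_{v\in N(u)}e^{-|y_u-y_v|/S}\in[e^{-4},n],\qquad\pi_u(v)=e^{-|y_u-y_v|/S}/n_u\quad(v\in N(u)).$$
Give every vertex $v$ an independent exponential variable $\xi_v$ of mean 1. The *anchor* of $u$ is the neighbor minimizing $\xi_v/\pi_u(v)$. It has distribution $\pi_u$.

Link $u$ to its anchor and to a Poisson(1) number of independent samples from $\pi_u$. Lemma 2.3 implements this, using the second keys $\ln\xi_v\pm y_v/S$ for the anchors. With high probability each vertex picks $O(\log n)$ links, all with $|y_\ell|\le\Lambda S$.

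*Short paths.* Fix a power of two $j$, and consider the hard edges with $\min(n_u,n_v)\in[j,2j)$. The minimum of $\xi_v/\pi_u(v)$ is exponential with mean 1. So, with high probability, the anchors of all their endpoints lie in $X_j=\{v:\xi_v\le\Lambda/j\}$, and $|X_j|=O(\Lambda n/j)$.

Fix the anchors and scan these edges, maintaining an initially empty auxiliary graph on $X_j$. Call an edge *open* if the anchors of its endpoints are currently at distance more than $2\log_2n$. For an open edge, reveal whether a Poisson sample picked it. If so, join the two anchors.

The auxiliary graph has girth greater than $2\log_2n$, so it has $O(\Lambda n/j)$ edges. Each open edge is picked with probability $\Omega(1/j)$, independently of the past. By a Chernoff bound, only $O(\Lambda n)$ edges are open with high probability. The endpoints of every other edge are joined by at most $6\log_2n+2\le\Lambda$ links. There are $O(\log n)$ values of $j$.

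*Forests.* Give each vertex an exponential shift of mean $4\Lambda$. Assign each vertex to the center minimizing link distance minus shift. Shortest paths to the centers form a forest whose depth is at most the largest shift, which is at most $D$ with high probability.

By memorylessness, the winning center at $u$ leads by more than $2\Lambda$ with probability at least $e^{-1/2}$. Its tree then contains the ball of radius $\Lambda$ around $u$. After $O(\log n)$ repetitions every vertex has such a tree with high probability, and we choose it as the home tree. The lead is found by keeping the two best centers at each vertex during the shortest-path search.

Only open edges can be uncovered. We list the uncovered edges using tree identifiers as second keys.

*Weak links.* Mark a link weak if the group $\gamma$ of the vertex that picked it has $m_\gamma<1/2$. This group has $a_\gamma\ge1$, so lowering $a_\gamma$ by $1/4$ would decrease $\Phi(y,a)$ by more than $1/16$. There are thus at most $16B'$ such groups, which gives $\tilde O(B)$ weak links.

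For all other picking vertices, $\pi_u(v)\le2W_{uv,S}$. The expected number of times $u$ picks $v$ is $2\pi_u(v)$, and each link lies in $O(\log n)$ forests. This gives (5). ∎

### 5.2 The Tree-Cutting Procedure

**Lemma 5.3.** *Let $A$ be a linear function plus $\tilde O(n)$ hinges, with $A(0)=0$. Suppose that, for a known $L=\tilde O(B)$, every move satisfies*
$$A(\delta)+f^{\rm hard}\cdot\delta\ge P/32-L.$$
*Then a cheap procedure returns a random move and a vector $q$ such that:*

1. *$\delta$ minimizes $A(\delta)+q\cdot\delta$ over $\mathcal D$;*
2. $(q-f^{\rm hard})\cdot\delta\ge-P/256$;
3. *for every fixed $\delta^\circ\in\mathcal D$,*
$$\mathbb E\big[(q-f^{\rm hard})\cdot(\delta-\delta^\circ)\big]\ge-\mathbb E[P]/256-\tfrac\varepsilon2Q(\delta^\circ).$$

*Proof.* Apply Lemma 5.2 to every layer and scale, regarding copies of a link in different trees as distinct. A link of scale $S$ has *tolerance*
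$$\sigma_\ell=\sigma_S=\frac{S}{2048\Lambda D}.$$
Initially, cut all weak links. The *pieces* of a tree are its components after the cut links are removed. The *top* of a piece is its vertex nearest the root.

For distinct pieces $X,X'$ of a tree $T$, form a *bundle* from the covered edges $uv$ with $u\in X$, $v\in X'$, and $T$ the home tree of $u$. Its two ends are the tops of $X$ and $X'$. Each uncovered edge is a bundle by itself, with its own endpoints as ends.

For a bundle $\mathcal B$, let $b_{\mathcal B}=\sum_{e\in\mathcal B}b_e$, let $S_{\mathcal B}$ be its scale, and let $\Delta_{\mathcal B}$ be the difference of $\Delta$ between its ends. The bundles are disjoint, and each hard edge outside them lies within one piece. For $e\in\mathcal B$, the difference $\Delta_e-\Delta_{\mathcal B}$ is a signed sum of $\Delta_\ell$ over a set $\operatorname{path}(e)$ of at most $2D$ uncut links.

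*One iteration.* Use Theorem 2.1 to minimize
$$A(\delta)+\sum_{\mathcal B}2b_{\mathcal B}\Big(-\delta_{\mathcal B}-\frac{S_{\mathcal B}}{2\Lambda}\Big)_+$$
over $\delta\in\mathcal D$, subject to $|\delta_\ell|\le\sigma_\ell$ for every uncut link. This problem is feasible at 0 and has a bounded domain.

The optimality conditions give link multipliers $\mu_\ell$ with $\mu_\ell\delta_\ell=|\mu_\ell|\sigma_\ell$, and hinge multipliers $\chi_{\mathcal B}\in[0,1]$. Property 1 holds for the vector $q$ defined by
$$q\cdot\Delta=\sum_\ell\mu_\ell\Delta_\ell-2\sum_{\mathcal B}\chi_{\mathcal B}b_{\mathcal B}\Delta_{\mathcal B}.$$

Set $\chi_e=\chi_{\mathcal B}$ for $e\in\mathcal B$, and $\chi_e=0$ for the other hard edges. We check (2), writing $S=S(e)$ and recalling that $S<y_e<4S$.

- If $e$ lies within a piece, then $|\delta_e|\le S/(1024\Lambda)$.
- If $e\in\mathcal B$, then $|\delta_e-\delta_{\mathcal B}|\le S/(1024\Lambda)$. Also, $\chi_{\mathcal B}>0$ implies $\delta_{\mathcal B}\le-S/(2\Lambda)$, and $\chi_{\mathcal B}<1$ implies the reverse inequality.

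So we have a move. Furthermore,
$$(q-f^{\rm hard})\cdot\Delta=\sum_\ell\mu_\ell\Delta_\ell+\sum_{\mathcal B}\sum_{e\in\mathcal B}2\chi_eb_e(\Delta_e-\Delta_{\mathcal B}),\tag{6}$$
$$\sum_{e\text{ hard}}4D\sigma_{S(e)}\chi_eb_e\le P/512.\tag{7}$$
Hence $(q-f^{\rm hard})\cdot\delta\ge\sum_\ell|\mu_\ell|\sigma_\ell-P/512$, which proves Property 2.

Property 1 gives $A(\delta)+q\cdot\delta\le0$. Combining this with the last inequality, the hypothesis and (7) yields
$$\sum_\ell|\mu_\ell|\sigma_\ell+\sum_{e\text{ hard}}4D\sigma_{S(e)}\chi_eb_e\le L .$$
We can therefore end the iteration by taking at most one of the following actions.

- With probability $|\mu_\ell|\sigma_\ell/L$, cut the link $\ell$.
- With probability $4D\sigma_{S(e)}\chi_eb_e/L$, cut all links in $\operatorname{path}(e)$.

Perform $J$ iterations, and return the move and vector from a uniformly random one.

*Property 3.* Define
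$$\operatorname{load}(\ell)=|\mu_\ell|+\sum_{e:\ \ell\in\operatorname{path}(e)}2\chi_eb_e,\qquad o_\ell=(|\delta_\ell^\circ|-\sigma_\ell)_+ .$$
An iteration cuts $\ell$ with probability at least $\sigma_\ell\operatorname{load}(\ell)/L$. A link is cut at most once and has load zero afterwards. So, given the forests, its expected load in the returned iteration is at most $L/(J\sigma_\ell)$.

For an uncut link, $\mu_\ell(\delta_\ell-\delta_\ell^\circ)\ge-|\mu_\ell|o_\ell$ and $|\delta_\ell-\delta_\ell^\circ|\le2\sigma_\ell+o_\ell$. Equations (6) and (7) give
$$(q-f^{\rm hard})\cdot(\delta-\delta^\circ)\ge-P/256-\sum_{\ell\text{ not weak}}\operatorname{load}(\ell)\,o_\ell .$$
Since $o_\ell/\sigma_\ell\le(2048\Lambda D)^2H(\delta_\ell^\circ/S)$, inequality (5) bounds the expectation of the last sum by $\tilde O(L/J)\,Q(\delta^\circ)$. A suitable $J=\tilde O(B)$ proves Property 3.

*Running time.* Only $\tilde O(B)$ links are ever cut, so the trees containing cuts have $\tilde O(B)$ pieces in total. There are thus $\tilde O(n+B^2)=\tilde O(n)$ bundles. All calls to Theorem 2.1 together take $\hat O(nB)\le\hat O(n^2/B)$ time.

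When a piece $X$ is created, we compute for every vertex of its tree the total $b$-weight of its bundled edges to $X$ and from $X$. By Lemma 5.2(1), the tree meets only $\tilde O(1)$ cells. For a fixed pair of cells, being hard and having the right home tree are conditions on the two endpoints separately. Also, $b_{uv}$ is a sum of $\tilde O(1)$ terms, each a function of $u$ times a function of $v$, by the factorization in Lemma 2.3.

Hence $\tilde O(1)$ products and $\tilde O(n)$ time update all bundle weights involving $X$. The same computation, followed by a scan of one adjacency row, samples an edge of a chosen bundle proportionally to $b_e$. The procedure uses $\tilde O(B)$ products in total. ∎

### 5.3 The Sparse Regularizer

For a convex function $R$, let $J_R(x,x')=R(x)+R(x')-2R((x+x')/2)$.

**Lemma 5.4.** *Let $K\ge1$ and $0<\nu\le1/8$, with $K$ and $1/\nu$ polylogarithmic. With high probability, a cheap procedure builds a sum $R$ of $\tilde O(n)$ hinges with $R(0)=0$ such that, for all $\delta,\delta'\in\mathcal D$,*
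$$R(\delta)\le O(K\Lambda)\,Q(\delta),\qquad J_R(\delta,0)\ge\Omega(K)\,Q(\delta),\tag{8}$$
$$Q(\delta-\delta')\le O(\nu)\big(Q(\delta)+Q(\delta')\big)+O\Big(\frac1{\nu K}\Big)J_R(\delta,\delta').\tag{9}$$

*Proof.* For each scale $S$, take the graph with weights $W_{e,S}$ and add a spanning star with edge weights $e^{-\Lambda}$. The star contributes negligibly to all sums below.

We sparsify this graph by the chain method of [LMP13, KLM+14]. Start with a polynomially large star weight, so that the star alone is a factor-2 spectral approximation. Then repeatedly halve the star weight. At each stage, Theorem 2.2 applied to the previous sparsifier supplies vectors $p_u$, and we sample edges proportionally to their weight times $\|p_u-p_v\|^2$. Expanding the square shows that Lemma 2.3 supports this sampling.

Let $\widetilde W_{e,S}$ be the final weights. We have
$$H(z)=\Theta\Big(\int_0^1|e^{i\xi z}-1|^2\,\xi^{-2}\,d\xi\Big).$$
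Applying the spectral approximation to the vectors $(e^{i\xi\Delta_v/S})_{v\in V}$ and integrating gives
$$\sum_{e,S}\widetilde W_{e,S}\,H(\Delta_e/S)=\Theta(Q(\Delta))\qquad\text{for all }\Delta\in\mathcal D-\mathcal D.\tag{10}$$

Let $\psi(z)=(1+|z|)\ln(1+|z|)-|z|$, so that $\psi''(z)=1/(1+|z|)$. On the relevant range, $\psi\le\Lambda H$. With $w=\max(|z|,|z'|)$ we have $J_\psi(z,z')\ge(z-z')^2/(4(1+w))$. Hence
$$J_\psi(z,0)\ge H(z)/8,\qquad H(z-z')\le\nu H(w)+8J_\psi(z,z')/\nu .$$
For $w>1$, the second inequality uses $|z-z'|\le\nu w+(z-z')^2/(\nu w)$.

Let $\tilde\psi$ interpolate $\psi$ linearly at 0 and at the points $\pm e^{-\Lambda}(1+\nu)^j$, $j\ge0$. It has $\tilde O(1)$ pieces on the relevant range, and $0\le\tilde\psi-\psi\le\nu^2H+e^{-2\Lambda}$. So the three inequalities for $\psi$ also hold for $\tilde\psi$, with different absolute constants. By (10), the function
$$R(\delta)=K\sum_{e,S}\widetilde W_{e,S}\,\tilde\psi(\delta_e/S)$$
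satisfies (8) and (9). ∎

### 5.4 The Final Construction of the Move

*Proof of Lemma 4.1.* We use the standard follow-the-regularized-leader scheme. Let $K=\Lambda^{22}$ and $I=K^{3/2}$. Build $R$ by Lemma 5.4, with $\nu$ a sufficiently large constant times $\Lambda^2/K$. Claim 5.1 and (9) show that, for every move and every $\delta'\in\mathcal D$,
$$|f^{\rm soft}\cdot(\delta'-\delta)|\le P/64+J_R(\delta,\delta')+O(\Lambda^4/K)\big(Q(\delta)+Q(\delta')\big).\tag{11}$$

Start with $\zeta_0=0$. For $i=1,\dots,I$, apply Lemma 5.3, with fresh randomness, to
$$A_i(\delta)=(\zeta_{i-1}+g)\cdot\delta+R(\delta),\qquad L=5IB' .$$
It returns a move with data $\delta_i,f_i,P_i$, and a vector $q_i$. Set
$$g_i=g+q_i+f_i^{\rm soft},\qquad\zeta_i=\zeta_{i-1}+g_i .$$
Output the move from a uniformly random index $i$. This procedure is cheap because $I=\tilde O(1)$.

For the analysis, let
$$C_i=-\min_{\delta\in\mathcal D}\big(\zeta_i\cdot\delta+R(\delta)\big)\ge0,$$
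with the minimum attained at $\delta_i'$. We show by induction that $C_i\le2iE$ and that every call to Lemma 5.3 is valid. Clearly $C_0=0$.

Comparing $\delta$ with $\delta/2\in\mathcal D$ and using (8) gives
$$\zeta_i\cdot\delta+R(\delta)\ge-2C_i+\Omega(K)Q(\delta).\tag{12}$$
In particular, $KQ(\delta_i')=O(C_i)$. By (12), Lemma 4.2(1) and Claim 5.1, every move satisfies
$$A_i(\delta)+f^{\rm hard}\cdot\delta\ge\Omega(K)Q(\delta)+P/32-2C_{i-1}-E .$$
Since $E\le B'$, the $i$th call is valid. This inequality and Properties 1 and 2 of Lemma 5.3 also give $KQ(\delta_i)=O(C_{i-1}+E)$.

The function $A_i(\delta)+q_i\cdot\delta$ is $R$ plus a linear function, and $\delta_i$ minimizes it over $\mathcal D$. Its value at $\delta_i'$ therefore exceeds its value at $\delta_i$ by at least $J_R(\delta_i,\delta_i')$. Adding $f_i^{\rm soft}\cdot\delta_i'$ and applying (11), we obtain
$$-C_i\ge-C_{i-1}+g_i\cdot\delta_i-P_i/64-O(\Lambda^4/K^2)\,(C_i+C_{i-1}+E).\tag{13}$$
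Lemmas 4.2(1) and 5.3(2) give $g_i\cdot\delta_i-P_i/64\ge-E$. As $I\Lambda^4/K^2=\Lambda^{-7}$, inequality (13) implies $C_i\le2iE$. This completes the induction.

The last term of (13) is now $O(\Lambda^{-7})E$. Sum (13) over $i$, and use $-C_I\le\zeta_I\cdot\delta^\circ+R(\delta^\circ)$ together with (8). The result is
$$\frac1I\sum_i g_i\cdot(\delta_i-\delta^\circ)\le\frac1{64I}\sum_iP_i+O(\Lambda^{-7})\big(Q(\delta^\circ)+E\big).$$
Finally, $g+f_i=g_i-(q_i-f_i^{\rm hard})$. Taking expectations and applying Lemma 5.3(3) gives
$$\mathbb E\big[(g+f)\cdot(\delta-\delta^\circ)\big]\le\Big(\frac1{64}+\frac1{256}\Big)\mathbb E[P]+\Big(\frac\varepsilon2+O(\Lambda^{-7})\Big)\big(Q(\delta^\circ)+E\big).$$
Since $\varepsilon=\Lambda^{-6}$, this proves the lemma. ∎
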